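\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\cx}{cx}
\newcommand{\bigast}{\mathop{\mbox{\LARGE$\ast$}}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathscr P}
\newcommand{\cW}{\mathscr W}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
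\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Free factors and del Pezzo fibrations]{Free factors of groups of birational transformations of del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of birational transformations of a complex del Pezzo fibration, of any degree and over any base of positive dimension, has continuum many cyclic free factors, provided that the generic fibre is not birationally superrigid. Over a curve, this covers all degrees $d\ge 2$. We also answer a question of Cantat in every dimension: if $\Bir(X)$ is simple and uncountable, then $X$ is a rational curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quotients of groups of birational transformations}
Let $X$ be a complex algebraic variety and $\Bir(X)$ its group of birational transformations. Cantat and Lamy proved that $\Bir(\PP^2)$ is not simple \cite{CL}. In dimension at least $3$, Blanc, Lamy and Zimmermann constructed surjections $\Bir(X)\to\bigoplus\ZZ/2$ for a large class of conic bundles, which contains all products $\PP^1\times B$ \cite{BLZ}; see also \cite{Flo}. For fibrations in cubic surfaces, Blanc and Yasinsky obtained the following.

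\begin{thm}[{\cite[Theorem A]{BY}}]\label{thm:BY}
Let $X\to B$ be a complex del Pezzo fibration of degree $3$ over a curve. Then some homomorphism $\Bir(X)\to\bigast_{\NN}\ZZ/2$ is surjective on the subgroup $\Bir(X/B)$ of transformations over $B$.
\end{thm}

Two later results are close to this one. Zikas proved that $\Bir(X)$ is itself a free product when $X$ is $\PP^3$ or a smooth cubic threefold \cite{Zik}, by finding explicit Sarkisov links which occur in no relation. Blanc, Schneider and Yasinsky constructed quotients for fibrations in non-trivial Severi--Brauer surfaces, and deduced that $\Bir(\PP^n)$ surjects onto a free group of rank $|\CC|$ for $n\ge4$ \cite{BSY}. The simplicity of $\Bir(X)$ for fibrations of degree $2$ and $1$ was left open in \cite{BY}, where the genus of the blown-up curves, which drives the proof, gives no information.

\subsection{Del Pezzo fibrations over any base}
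By a \emph{del Pezzo fibration of degree $d$} we mean a dominant morphism $X\to B$ of complex varieties, with $\dim B\ge1$, whose generic fibre $S$ is a smooth del Pezzo surface of degree $d$ and Picard rank $1$ over $\CC(B)$. Every terminal Mori fibre space of relative dimension $2$ and dimension at least $3$ is of this kind. We have $\Bir(X/B)=\Bir(S)$. A closed point of $S$ is \emph{in general position} if its blow-up is a del Pezzo surface.

Our main result determines all del Pezzo fibrations for which the conclusion of Theorem~\ref{thm:BY} holds. For each of them, it replaces the countable quotient with an uncountable free factor.

\begin{maintheorem}\label{thm:main}
Let $X\to B$ be a del Pezzo fibration with generic fibre $S$. The following are equivalent.
\begin{enumerate}
\item The surface $S$ has a closed point in general position.
\item $\Bir(S)\neq\Aut(S)$.
\item Some homomorphism $\Bir(X)\to\bigast_{\NN}\ZZ/2$ is surjective on $\Bir(X/B)$.
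\item There are a subgroup $G_0\supseteq\Aut(S)$, a set $I$ with $|I|=|\CC|$, and elements $\varphi_i\in\Bir(X/B)$, either all of order $2$ or all of infinite order, such that
\[
\Bir(X)=G_0\ast\Big(\bigast_{i\in I}\langle\varphi_i\rangle\Big).
\]
\end{enumerate}
If $B$ is a curve, these conditions hold if and only if $d\ge 2$, and the $\varphi_i$ can then be chosen to be Bertini involutions.
\end{maintheorem}

Over any base, condition (1) is automatic for $d\in\{5,8,9\}$. For $d\in\{3,4,6\}$ it amounts to the existence of a closed point of degree less than $d$ (Remark~\ref{rem:points}).

\begin{ex}
Let $V\to\PP^n$, $n\ge3$, be a double cover branched over a smooth quartic. The preimage of a general line is an elliptic curve $C$, and projection from the line turns the blow-up of $C$ into a del Pezzo fibration of degree $2$ over $\PP^{n-2}$. A general point of $C$ gives a rational point of the generic fibre in general position. So $\Bir(V)$ has $\bigast_{\CC}\ZZ/2$ as a free factor. This includes all smooth quartic double solids.
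\end{ex}

In the situation of Theorem~\ref{thm:main}, the group $\Bir(X)$ has trivial centre, and killing one $\varphi_i$ shows that it is not Hopfian. The decomposition also restricts its generating sets.

\begin{maintheorem}\label{thm:kernel}
Assume that $X$ satisfies the conditions of Theorem~\ref{thm:main}. The kernel of the projection $\Bir(X)\to\bigast_{I}\langle\varphi_i\rangle$ contains every connected algebraic subgroup of $\Bir(X)$. It also contains every transformation which permutes the general fibres of some rational fibration $X\dashrightarrow Z$ in rational curves.
\end{maintheorem}

For $X=\PP^2\times\PP^{n-2}$, this extends \cite[Theorems B and C]{BY} to $\Bir(\PP^n)$ for all $n\ge3$, as asked there, and allows a non-trivial action on $Z$. For $\PP^n$ with $n\ge 4$, the fact that connected algebraic subgroups do not generate already follows from the work of Lin and Shinder \cite{LS}.

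\subsection{There are no ``large'' simple groups of birational transformations}
One motivation of \cite{BY} was a question of Cantat: can $\Bir(X)$ be infinite-dimensional and simple as an abstract group? The answer is negative for curves and surfaces \cite[\S1.2]{BY}. We show that it is always negative.

\begin{maintheorem}\label{thm:simple}
Let $X$ be a complex variety such that $\Bir(X)$ is uncountable. Then $\Bir(X)$ is simple if and only if $X$ is a rational curve. If $X$ is not ruled, then $\Bir(X)$ is isomorphic to a proper retract of itself.
\end{maintheorem}

The proof is short and independent of Theorem~\ref{thm:main}. Ruled varieties are covered by \cite{CL,BLZ}. For the others, we apply the specialization homomorphism of Matsusaka and Mumford \cite{MM}, used for $\Bir(X)$ by Chen, Ji and Stapleton \cite{CJS}, to a constant family.

\subsection{Strategy of the proof}
We do not use relations between Sarkisov links. The group $\Bir(X)$ acts on the convex cone $\cP$ of big and semiample classes on all birational models of $X$. Consider a fibration of a model of $X$ whose generic fibre $Y$ is a del Pezzo surface of Picard rank $2$. It defines a hyperplane in $\cP$, formed by the classes whose trace on $Y$ is proportional to $K_Y$.

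We call $Y$ a \emph{wall} if it has no points of small degree and its moduli map is complicated enough (Definition~\ref{def:wall}). In Section~\ref{sec:walls} we prove that the hyperplanes of distinct walls are disjoint, so that the walls are the edges of a tree. In Section~\ref{sec:construction} we blow up $S$ to obtain many inequivalent walls whose stabilizers have order at most $2$. Bass--Serre theory then gives the free product.

Several ideas come from earlier work. Lamy and Zimmermann built a tree from Bertini involutions of the plane over a non-closed field \cite{LZ}. Hacon and McKernan read Sarkisov links on the boundary of the pseudo-effective cone \cite{HM}. The use of boundedness of Fano varieties to isolate complicated links is due to \cite{BLZ,BY}. Here complexity is measured by the moduli of $Y$ rather than by the centre of the blow-up, and this is what makes degree $2$ accessible.

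\begin{rem}\label{rem:degree1}
In degree $1$ our answer to the simplicity question is partial. Let $X\to B$ have degree $1$ over a curve, and assume that $\Bir(X)$ is simple of order greater than $2$. By Theorem~\ref{thm:simple}, this group is countable. Moreover, $B$ is rational. Otherwise $\Bir(X)$ would preserve the fibration and act semilinearly on the superrigid surface $S$, so the Bertini involution would be central. We do not know whether the remaining case occurs.
\end{rem}

\section{Preliminaries}

\subsection{Notation and conventions}\label{sec:notation}
Varieties and curves are irreducible, and $g(C)$ is the geometric genus of a curve $C$. A constant function has degree $0$. Divisor classes have rational coefficients, and convexity is understood over $\QQ$. A class is \emph{$\QQ$-effective} if a positive multiple has a non-zero section. A \emph{contraction} is a projective surjective morphism of normal varieties with connected fibres.

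Until \S\ref{sec:last}, we fix a uniruled variety $X$ of dimension $n\ge3$. We put $L=\CC(X)$ and identify $G=\Bir(X)$ with $\Aut(L/\CC)$.
\begin{itemize}
\item A \emph{model} is a smooth projective complex variety $W$ with an identification $\CC(W)=L$.
\item For a subfield $\CC\subset F\subset L$, an \emph{$F$-surface} is a smooth projective geometrically rational surface over $F$ whose function field is identified with $L$. If one exists, $F$ is called a \emph{base field}. Two $F$-surfaces are equal if the induced birational map between them is an isomorphism.
\item A model $W$ is \emph{fibred over $F$} if the inclusion $F\subset L$ comes from a morphism $W\to B$ to a smooth projective variety. Its generic fibre is written $W_F$. The pull-back $A$ of an ample class of $B$ is called a \emph{base class} of $F$.
\end{itemize}

A base field has transcendence degree $n-2$ and is algebraically closed in $L$, so there are no strict inclusions between base fields. This has the following consequence.

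\begin{rem}\label{rem:fields}
Let $W$ be fibred over both $F$ and $F'$. If a base class of $F'$ has Iitaka dimension $0$ on $W_F$, then the elements of $F'$ are constant on $W_F$. Hence $F'\subseteq F$, and so $F'=F$.
\end{rem}

Let $\cP\subset\varinjlim\Pic(W)_\QQ$ be the convex cone of big and semiample classes, the limit being taken over all models under pull-back. Let $T$ be an $F$-surface and $H\in\varinjlim\Pic(W)_\QQ$. Choose a model $W$ carrying $H$, fibred over $F$, such that $\sigma\colon W_F\to T$ is a morphism. The \emph{trace}
\[
H_T=\sigma_*(H|_{W_F})\in\Pic(T)_\QQ
\]
is independent of $W$ and linear in $H$. We say that $H$ \emph{descends to $T$} if $H|_{W_F}=\sigma^*H_T$.

Every ample class $D$ on $T$ has a \emph{lift}, that is, a class $H\in\cP$ which descends to $T$ and has trace $D$. Indeed, embed $T$ in $\PP^s_F$ by a multiple $mD$, take its closure in $\PP^s\times B$, and pull back $\frac1m(\mathcal O(1)+A)$ to a resolution.

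All these notions depend only on $L/\CC$, so they are preserved by $G$.

\subsection{Minimal models and boundedness}
Let $W\dashrightarrow W'$ be a birational map which extracts no divisor, with common resolution $p\colon\widetilde W\to W$, $q\colon\widetilde W\to W'$. Let $D$ be a class on $W$ with $\QQ$-Cartier push-forward $D'$. The map is \emph{$D$-non-positive} if $p^*D=q^*D'+R$ with $R$ effective and $q$-exceptional. It is \emph{$D$-negative} if, in addition, $R$ contains the strict transform of every contracted divisor.

We use the main results of \cite{BCHM} in the following form; see in particular Corollaries 1.1.5 and 3.9.2 there.

\begin{thm}\label{thm:BCHM}
Let $W$ be smooth and projective, and let $\mathscr Q$ be the convex hull of finitely many big and semiample classes. Then
\[
\mathscr E=\{H\in\mathscr Q\mid K_W+H\text{ is pseudo-effective}\}
\]
is a rational polytope. There are finitely many birational maps $W\dashrightarrow W_i$ to $\QQ$-factorial projective varieties, extracting no divisor, such that for each $H\in\mathscr E$ one of them is $(K_W+H)$-negative and makes $K_W+H$ semiample. In particular, $K_W+H$ is $\QQ$-effective for $H\in\mathscr E$.
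\end{thm}

\begin{thm}[{\cite[Corollary 1.2]{Bir21}, \cite[Theorem 1.2]{Bir19}}]\label{thm:BAB}
Fix $r\ge 1$ and $\varepsilon>0$.
\begin{enumerate}
\item The projective varieties $V$ of dimension $r$ which admit a big boundary $\Delta$, with $(V,\Delta)$ $\varepsilon$-lc and $K_V+\Delta\sim_\QQ0$, form a bounded family.
\item There is an integer $m$ such that $|-mK_V|$ defines a birational map for every $\varepsilon$-lc Fano variety $V$ of dimension $r$.
\end{enumerate}
\end{thm}

\subsection{Points on del Pezzo surfaces}

\begin{thm}[{\cite[\S\S29--30]{Man}, \cite{Kol02}, \cite{STV}}]\label{thm:unirational}
A del Pezzo surface over a field of characteristic $0$ is unirational if it has degree at least $3$ and a rational point, or degree $2$ and a rational point in general position.
\end{thm}

\begin{rem}\label{rem:points}
Let $S$ be a del Pezzo surface of degree $d$ over a field $F$ of characteristic $0$. Let $E/F$ be an extension of degree $e<d$ such that $S_E$ is unirational. The Weil restriction $R_{E/F}(S_E)$ is a unirational form of $S^e$, so its $F$-points are dense. A general one defines a closed point of $S$ in general position with residue field $E$. Thus, for $d\ge3$, there is a point in general position as soon as there is a closed point of degree less than $d$. For $d=5$ there is always a rational point.

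Suppose that $S$ has Picard rank $1$. Then $d\neq7$. If $d=9$, then $S$ is a Severi--Brauer surface and has a point of degree at most $3$. If $d=8$, then $S$ is the Weil restriction of a conic over a quadratic extension. The Weil restriction of a reduced divisor of degree $2$ on this conic provides a point of degree at most $4$.
\end{rem}

\subsection{Complexity of a rational function}

\begin{mydef}
Let $Z$ be a projective variety of positive dimension and $f\in\CC(Z)$. The \emph{complexity} $\cx(f)$ is the least integer $N$ with the following property. Given countably many proper closed subsets of $Z$, there is a curve $C$, contained in none of them, on which $f$ is generically defined and
\[
2g(C)+\deg(f|_C)\le N.
\]
\end{mydef}

This number depends only on $f$ and on the field $\CC(Z)$.

For $1\le\delta\le4$, let $M_\delta$ be the coarse moduli space of smooth complex del Pezzo surfaces of degree $\delta$, and let $j\in\CC(M_\delta)$. A del Pezzo surface $Y$ of degree $\delta$ over $F\supset\CC$ gives an $F$-point of $M_\delta$. When $j$ is regular at this point, we denote its value by $j(Y)\in F$.

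\section{Walls and the associated tree}\label{sec:walls}

Throughout this section we fix $\delta\in\{1,2,3,4\}$ and $j\in\CC(M_\delta)$.

\subsection{Fibrations on varieties of Fano type}

\begin{prop}\label{prop:bounded}
There is an integer $N=N(n,\delta,j)$ with the following property. Let $(V,\Delta)$ be a projective $\frac12$-lc pair of dimension at most $n$, with $K_V$ $\QQ$-Cartier, $\Delta$ big and $K_V+\Delta\sim_\QQ0$. Let $V\to Z$ be a contraction, with $\dim Z\ge1$, whose generic fibre $Y$ is a smooth del Pezzo surface of degree $\delta$ such that $j(Y)$ is defined. Then $\cx(j(Y))\le N$.
\end{prop}

\begin{proof}
Here ``bounded'' means bounded in terms of $n,\delta,j$. Put $r=\dim V$. By Theorem~\ref{thm:BAB}(1), $V$ is a fibre of one of finitely many families $\mathcal V\subset\PP^s\times U\to U$ of finite type. Let $\Lambda$ be the hyperplane class of $V$, so that $\Lambda^r$ is bounded.

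We first find a bounded $a$ such that $-aK_V-\Lambda$ is big. The variety $V$ is of Fano type, so it has an anticanonical model $V\dashrightarrow V'$ by \cite{BCHM}. This map is crepant for $(V,\Delta)$, hence $V'$ is a $\frac12$-lc Fano variety. Let $M$ be the pull-back of $-K_{V'}$ to a common resolution. It is nef, the class $-K_V-M$ is $\QQ$-effective, and $M^r\ge m^{-r}$ with $m$ as in Theorem~\ref{thm:BAB}(2). Adjunction on a general curve section of $V$ gives
\[
M\cdot\Lambda^{r-1}\le-K_V\cdot\Lambda^{r-1}\le(r-1)\Lambda^r+2.
\]
The sequence $M^i\cdot\Lambda^{r-i}$ is log-concave \cite[\S1.6]{Laz}, so $M^{r-1}\cdot\Lambda$ is bounded too. We can therefore choose a bounded $a$ with $aM^r>rM^{r-1}\cdot\Lambda$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $aM-\Lambda$ is big, and hence so is $-aK_V-\Lambda$.

Let $Y_z$ be a general fibre and $\lambda=\Lambda|_{Y_z}$. As $-aK_{Y_z}-\lambda$ is big, we get
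\[
0<-K_{Y_z}\cdot\lambda\le a\delta,\qquad 0<\lambda^2\le a^2\delta.
\]
This leaves finitely many possibilities for the Hilbert polynomial of $Y_z$. Let $\mathcal H\to U$ be the open part of the relative Hilbert scheme which parametrizes smooth del Pezzo surfaces of degree $\delta$ with these polynomials, at which $j$ is defined. It is quasi-projective, and $j$ induces a regular function on it.

The normal bundle of $Y_z$ in $V$ is trivial of rank $\dim Z$. So the Hilbert scheme of $V$ has dimension at most $\dim Z$ at $[Y_z]$, and $z\mapsto[Y_z]$ is birational onto an irreducible component of a fibre of $\mathcal H\to U$. Fix a projective embedding of $\mathcal H$ in which $j$ is a ratio of two coordinates. The closures of the components of the fibres have bounded degree. Their general linear curve sections have bounded genus, and $j$ has bounded degree on them. A very general such section lies in none of countably many given proper closed subsets, which proves the claim.
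\end{proof}

\subsection{Walls}

\begin{mydef}\label{def:wall}
A \emph{wall} is an $F$-surface $Y$, for some base field $F\subset L$, such that:
\begin{enumerate}
\item $Y$ is a del Pezzo surface of degree $\delta$ and Picard rank $2$;
\item every closed point of $Y$ has degree at least $\delta$;
\item $j(Y)$ is defined and $\cx(j(Y))>N$, with $N$ as in Proposition~\ref{prop:bounded}.
\end{enumerate}
For each wall, choose a linear form on $\Pic(Y)_\QQ$ with kernel $\QQ K_Y$, and let $\ell_Y(H)$ be its value on $H_Y$. We put
\[
\Pi_Y=\{H\in\cP\mid\ell_Y(H)=0\}.
\]
A class $H\in\cP$ is \emph{normalized for $Y$} if $H_Y=-K_Y$.
\end{mydef}

Each element of $\Pi_Y$ has a unique normalized positive multiple. Lifting ample classes close to $-K_Y$, we see that $\ell_Y$ takes both signs on $\cP$. Moreover, if $H$ is normalized for $Y$ and carried by $W$, then
\begin{equation}\label{eq:threshold}
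K_W+tH\text{ is not pseudo-effective for }t<1.
\end{equation}
Indeed, pseudo-effectivity would persist on higher models, whereas the push-forward of this class to $Y$ is $(1-t)K_Y$.

The next lemma is a form of the Noether--Fano inequality.

\begin{lem}\label{lem:NF}
Let $Y$ be a wall over $F$, let $H$ be normalized for $Y$, and let $T$ be an $F$-surface to which $H$ descends. Then the birational map $\sigma\colon T\dashrightarrow Y$ is a morphism. The class $K_T+H_T$ contains exactly one effective $\QQ$-divisor, and the support of this divisor is $\Exc(\sigma)$.
\end{lem}

\begin{proof}
Suppose first that $\sigma$ is a morphism. It is a sequence of blow-ups of closed points, whose degrees $q_i$ over $F$ are at least $\delta$. Let $\mathsf e_i$ be the total transforms of the exceptional divisors, and write $H_T=-\sigma^*K_Y-\sum m_i\mathsf e_i$. Since $H_T$ is nef and big,
\[
0<H_T^2=\delta-\sum q_im_i^2.
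\]
So $m_i<1$ for all $i$. Then $K_T+H_T=\sum(1-m_i)\mathsf e_i$ is effective with support $\Exc(\sigma)$. Being exceptional, it is the only effective divisor in its class.

In general, choose an $F$-surface $T'$ with morphisms $p\colon T'\to T$ and $\sigma'\colon T'\to Y$. Let $D$ be the effective divisor in the class $K_{T'}+H_{T'}$. The effective divisor $p^*p_*D+K_{T'/T}$ has the same class, hence equals $D$. Thus $\Exc(p)\subseteq\Exc(\sigma')$, and $\sigma'$ factors through $p$.
\end{proof}

The following statement is the only place where the complexity of a wall is used.

\begin{prop}\label{prop:key}
Let $Y$ be a wall over $F$ and let $H$ be normalized for $Y$. Let $W$ be a model which carries $H$ and is fibred over $F$, with base class $A$. Then $K_W+H-\varepsilon A$ is $\QQ$-effective for some $\varepsilon>0$.
\end{prop}

\begin{proof}
Put $D_t=K_W+H+tA$. By Lemma~\ref{lem:NF}, the class $D_0$ is $\QQ$-effective on $W_F$, so $D_t$ is $\QQ$-effective for $t\gg0$. Let $\tau\ge0$ be minimal such that $D_\tau$ is pseudo-effective. By Theorem~\ref{thm:BCHM}, $\tau$ is rational and $D_\tau$ is $\QQ$-effective.

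The same theorem gives a strictly decreasing sequence $t_0>t_1>\cdots$ tending to $\tau$, and a single map $W\dashrightarrow W'$ which is $D_{t_i}$-negative for all $i$, such that the push-forwards $D'_{t_i}$ are semiample. In the limit, the map is $D_\tau$-non-positive and $D'_\tau$ is nef.

Let $\Delta$ be $\frac1m$ times a smooth member of $|m(H+\tau A)|$, with $m\ge2$. The pair $(W,\Delta)$ is $\frac12$-lc, hence so is its image $(W',\Delta')$. Since $\Delta'$ is big, the base point free theorem shows that $D'_\tau=K_{W'}+\Delta'$ is semiample. Let $W'\to B_0$ and $W'\to B_1$ be the contractions defined by $D'_\tau$ and $D'_{t_1}$. The class $D'_{t_1}$ is a positive combination of the nef classes $D'_\tau$ and $D'_{t_0}$, so there is a factorization
\[
W'\longrightarrow B_1\longrightarrow B_0.
\]

We claim that $\CC(B_1)=F$ and that the generic fibre $Y'$ of $W'\to B_1$ is $Y$. The field $\CC(B_1)$ contains $F$ because $D_{t_1}=D_\tau+(t_1-\tau)A$. It is contained in $F$ because $D_{t_1}$ has Iitaka dimension $0$ on $W_F$. Next, write $p^*D_{t_1}=q^*D'_{t_1}+R$ on a common resolution. The class $q^*D'_{t_1}$ is trivial on the generic fibre over $F$. So $p_*R$ restricts to the effective divisor of Lemma~\ref{lem:NF} on $W_F$. Hence $W_F\dashrightarrow Y'$ contracts the same curves as $W_F\to Y$ and extracts none. The normal projective surfaces $Y$ and $Y'$ are thus isomorphic in codimension $1$, and therefore isomorphic.

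Suppose that $\dim B_0<\dim B_1$. Let $V$ and $Z$ be the fibres of $W'$ and $B_1$ over a general point of $B_0$. The pair $(V,\Delta'|_V)$ and the contraction $V\to Z$ satisfy the hypotheses of Proposition~\ref{prop:bounded}, so $\cx(j(Y)|_Z)\le N$. Given countably many proper closed subsets of $B_1$, we can choose $Z$ contained in none of them. It follows that $\cx(j(Y))\le N$, a contradiction.

So $B_1\to B_0$ is birational. On a resolution, $D_\tau$ is then the sum of an effective divisor and the pull-back of an ample class from $B_0$, where $\CC(B_0)=F$. By Kodaira's lemma, $D_\tau-\varepsilon A$ is $\QQ$-effective for all small $\varepsilon>0$. The minimality of $\tau$ forces $\tau=0$.
\end{proof}

\begin{prop}\label{prop:disjoint}
If $Y\neq Y'$ are walls, then $\Pi_Y\cap\Pi_{Y'}=\varnothing$. Moreover, each closed segment in $\cP$ meets $\Pi_Y$ for only finitely many walls $Y$.
\end{prop}

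\begin{proof}
Let $H,H'$ be normalized for walls $Y,Y'$ over $F,F'$. Take a model $W$ which carries both classes and is fibred over both fields. We first prove:
\begin{equation}\label{eq:same}
\text{if $(K_W+H)-\eta(K_W+H')$ is $\QQ$-effective for some $\eta>0$, then $Y=Y'$.}
\end{equation}
Let $A'$ be a base class of $F'$. By Proposition~\ref{prop:key} applied to $Y'$, the class $K_W+H-\eta\varepsilon A'$ is $\QQ$-effective for some $\varepsilon>0$. By Lemma~\ref{lem:NF}, $A'$ has Iitaka dimension $0$ on $W_F$, so $F=F'$ by Remark~\ref{rem:fields}. The same lemma now shows that every curve contracted by $W_F\to Y'$ is contracted by $W_F\to Y$. So $Y'\to Y$ is a birational morphism between del Pezzo surfaces of equal degree. This proves \eqref{eq:same}.

If $\Pi_Y$ meets $\Pi_{Y'}$, we can take $H'=tH$ with $t>0$. Both $K_W+H$ and $K_W+H'$ are pseudo-effective by Proposition~\ref{prop:key}. Then \eqref{eq:threshold} gives $t=1$, and \eqref{eq:same} gives $Y=Y'$.

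Now let $H_0,H_1\in\cP$ be carried by a model $W$. Choose $0<a<b$ such that, for all $H\in[H_0,H_1]$, the class $K_W+bH$ is pseudo-effective and $K_W+aH$ is not. Let $\mathscr Q$ be the convex hull of $aH_0,aH_1,bH_0,bH_1$, and let $\mathscr E$ be the polytope of Theorem~\ref{thm:BCHM}. By Proposition~\ref{prop:key} and \eqref{eq:threshold}, each wall whose hyperplane meets $[H_0,H_1]$ has a normalized class in $\mathscr E$.

Suppose that two such classes $H,H'$ lie in the relative interior of the same face. Then $H=\eta H'+(1-\eta)H''$ with $0<\eta<1$ and $H''\in\mathscr E$. The class $K_W+H''$ is $\QQ$-effective, and this remains true on higher models. By \eqref{eq:same}, the two walls coincide. Since $\mathscr E$ has finitely many faces, we are done.
\end{proof}

\subsection{The tree}
Let $\cW$ be a non-empty $G$-invariant set of walls. A \emph{chamber} is a non-empty subset of $\cP$ obtained by prescribing a strict sign for $\ell_Y$, for each $Y\in\cW$.

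Fix $Y\in\cW$. By Proposition~\ref{prop:disjoint}, each $\ell_{Y'}$ with $Y'\neq Y$ has a constant strict sign on the convex set $\Pi_Y$. These signs, together with either sign for $\ell_Y$, define two subsets of $\cP$. Both are non-empty. Indeed, take a segment on which $\ell_Y$ changes sign at a point $H$. Only finitely many other forms vanish somewhere on the segment, and none of them vanishes at $H$. So the points close to $H$ on its two sides belong to the two subsets. We call these two chambers the \emph{ends} of $Y$.

\begin{prop}\label{prop:tree}
The graph whose vertices are the chambers and whose edges are the elements of $\cW$ is a tree, on which $G$ acts.
\end{prop}

\begin{proof}
A segment joining two chambers meets finitely many hyperplanes $\Pi_Y$, at distinct points. At each of these points it passes from one end of $Y$ to the other. So the graph is connected. The edge $Y$ is the only one along which the sign of $\ell_Y$ changes, so it lies on no cycle. The construction is $G$-equivariant.
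\end{proof}

\begin{lem}\label{lem:vertex}
Let $S$ be a del Pezzo $F$-surface of Picard rank $1$, and let $\sigma\colon Y\to S$ be a birational morphism of $F$-surfaces with $Y\in\cW$. Let $v(S)$ be the end of $Y$ on which $\ell_Y$ has the sign that it takes on $-\sigma^*K_S$. Then $v(S)$ does not depend on $Y$.
\end{lem}

\begin{proof}
The class $-\sigma^*K_S$ is not proportional to $K_Y$, so $v(S)$ is defined. Fix a base class $A$ of $F$ and a lift $H_0$ of $-K_S$. For each wall $Y'\in\cW$, with base field $F'$, we express the sign of $\ell_{Y'}$ on $v(S)$ in terms of $A$ and $H_0$ only. Let $H_1$ be a lift of $-K_Y$. As $A_Y=0$, we have $H_1+tA\in\Pi_Y$ for all $t\ge0$.

Suppose that $\ell_{Y'}(A)\neq0$. Then $Y'\neq Y$, and letting $t$ tend to infinity shows that the required sign is that of $\ell_{Y'}(A)$.

Suppose that $\ell_{Y'}(A)=0$, so that $A_{Y'}=-bK_{Y'}$ with $b\ge0$. Take $H$ normalized for $Y'$ and a sufficiently high model $W$. The class $(H+tA)/(1+tb)$ is normalized for $Y'$ for all $t\ge0$. If $b>0$, Proposition~\ref{prop:key} shows in the limit that $K_W+A/b$ is pseudo-effective. This is impossible, since it restricts to the canonical class of the geometrically rational surface $W_F$. Hence $b=0$. So $A$ has Iitaka dimension $0$ on $W_{F'}$, and $F'=F$.

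We claim that in this second case the required sign is that of $\ell_{Y'}(H_0)$. For $Y'=Y$ this is the definition. For $Y'\neq Y$, it suffices to see that $[H_0,H_1]$ does not meet $\Pi_{Y'}$. A class on this segment descends to $Y$. If it belonged to $\Pi_{Y'}$, Lemma~\ref{lem:NF} would give a birational morphism $Y\to Y'$, and so $Y=Y'$.
\end{proof}

By construction, $v(gS)=g\,v(S)$ for $g\in G$. If the two extremal rays of $Y$ give birational morphisms to $S$ and $S'$, then $v(S)$ and $v(S')$ are the two ends of $Y$. This is because $-K_Y$ lies strictly between the two boundary rays of the nef cone.

\section{Construction of the free factors}\label{sec:construction}

Let $X\to B$ be a del Pezzo fibration of degree $d$ and put $F=\CC(B)$. Only the generic fibre $S$ matters, so we take $B$ smooth and projective. In \S\ref{sec:family} and \S\ref{sec:generic} we assume that $S$ has a closed point in general position. A bar denotes extension of scalars to $\overline F$.

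\subsection{A family of blow-ups}\label{sec:family}
Let $e_0<d$ be the least degree of a closed point of $S$. Let $e$ be the largest multiple of $e_0$ which is less than $d$, and put $\delta=d-e$. Then
\[
1\le\delta\le e_0\le e,
\]
and in particular $\delta\le4$. By Remark~\ref{rem:points}, we have $d\ne7$ and $e_0\neq5$ for $d\in\{8,9\}$. So either $\delta\le2$, or $(d,e)$ is one of $(6,3)$, $(9,6)$, $(8,4)$.

By Theorem~\ref{thm:unirational}, $S$ becomes unirational over an extension of degree $e_0$. This extension is a function field, so it has extensions of every degree. We obtain an extension $E/F$ of degree $e$ such that $S_E$ is unirational.

If $(d,e)=(8,4)$, we also arrange that the Galois closure of $E/F$ has group $\mathfrak S_4$. To do so, take a point $P$ of degree $4$ in general position. A general anticanonical curve of its blow-up maps isomorphically onto a curve of genus $1$ through $P$. The system $|P|$ embeds this curve in $\PP^3_F$, and its generic hyperplane section has Galois group $\mathfrak S_4$. By Hilbert's irreducibility theorem, valid over the function field $F$ \cite[Chapter 13]{FJ}, some hyperplane section defined over $F$ has the same group. We let $E$ be its residue field.

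Put $R=R_{E/F}(S_E)$. A general $P\in R(F)$ defines a closed point of $S$ of degree $e$, whose blow-up we denote by $Y_P$.

\begin{lem}\label{lem:family}
There is a dense open subset $R^\circ\subseteq R$ such that the following hold for all $P\in R^\circ(F)$.
\begin{enumerate}
\item The surface $Y_P$ satisfies conditions $(1)$ and $(2)$ of Definition~\ref{def:wall}.
\item If $\delta\neq3$, then $\Aut_F(Y_P)$ has order $2$ and exchanges the two extremal rays.
\item If $\delta=3$, then $\Aut_F(Y_P)$ is trivial. The second extremal ray gives a birational morphism $Y_P\to S'_P$, and the $F$-isomorphism class of $S'_P$ is independent of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows from Remark~\ref{rem:points} and from $e_0\ge\delta$.

For the automorphisms, recall that a general del Pezzo surface of degree $1,2,3,4$ over $\overline F$ has automorphism group $\ZZ/2$, $\ZZ/2$, $1$, $(\ZZ/2)^4$ respectively \cite[\S6]{DI}. If $d\ge6$, then $\overline{Y_P}$ is general in this sense. This settles the automorphisms when $\delta=3$.

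Let $\delta\le2$. The Bertini or Geiser involution is defined over $F$ and acts by $-1$ on $K_{Y_P}^\perp$, so it exchanges the rays. This proves (2) if $d\ge6$. If $d\le5$, the group $\Aut(\overline S)$ is finite, so a general set of $e$ points has trivial stabilizer. Then only the identity of $Y_P$ preserves both rays, and (2) follows again.

Let $\delta=4$. The conic classes of $\overline{Y_P}$ form five pairs $\{C,-K-C\}$. The group $(\ZZ/2)^4$ consists of the operations which switch an even number of pairs. Such an automorphism is defined over $F$ exactly when the set of switched pairs is Galois invariant. Two of the pairs contain the rulings $C_1,C_2$ of $\overline S$, and they form one Galois orbit. The other three correspond to the partitions of the four points into two pairs, and they form one orbit by the choice of $E$. So there is exactly one non-trivial $F$-automorphism. It sends $C_1+C_2$ to $-2K-C_1-C_2$, hence exchanges the rays.

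It remains to study $S'_P$ when $\delta=3$; compare \cite{BSY,KY}. If $d=9$, the second ray contracts the six conics through five of the six points. If $d=6$, write $\overline S$ as the blow-up of $p_1,p_2,p_3\in\PP^2$ and $\overline P=\{p_4,p_5,p_6\}$. The three conics through five of these points which omit $p_1$, $p_2$ or $p_3$ give disjoint lines of $\overline{Y_P}$. Their sum has class $-2K_{Y_P}-\mathsf e$, where $\mathsf e$ is the exceptional divisor over $P$. So this set of lines is Galois invariant and spans the second ray. In both cases, $S'_P$ is a del Pezzo surface of degree $d$ and Picard rank $1$.

We use the elementary obstruction of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. For an $F$-surface $T$, this is the class $\mathrm{ob}(T)\in\Ext^2(\Pic\overline T,\overline F{}^*)$ of the exact sequence of Galois modules
\[
1\to\overline F{}^*\to\overline F(T)^*\to\Div\overline T\to\Pic\overline T\to0.
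\]
Pull-back and push-forward by birational morphisms give maps between these sequences. So $\mathrm{ob}(S'_P)$ is the pull-back of $\mathrm{ob}(S)$ along
\[
\Pic\overline{S'_P}\hookrightarrow\Pic\overline{Y_P}=\Pic\overline S\oplus\ZZ^{\mathrm{Hom}_F(E,\overline F)}\to\Pic\overline S.
\]
Hence the Galois lattice $\Pic\overline{S'_P}$, its canonical class and $\mathrm{ob}(S'_P)$ are independent of $P$. We check that these data determine $S'=S'_P$.

For $d=9$, the class $\mathrm{ob}(S')$ is the Brauer class of $S'$, up to a universal sign, and this determines $S'$. For $d=6$, let $U\subset S'$ be the complement of the six lines. The lattice determines their classes, and so the exact sequence
\[
0\to\overline F[U]^*/\overline F{}^*\to\ZZ^6\to\Pic\overline{S'}\to0.
\]
The connecting map sends the class of the extension $\overline F[U]^*$ of $\overline F[U]^*/\overline F{}^*$ by $\overline F{}^*$ to $\mathrm{ob}(S')$, again up to a universal sign. This map is injective, because $\Ext^1(\ZZ^6,\overline F{}^*)=0$ by Hilbert's Theorem 90. So the extension is determined. Since $\overline U$ is a torus, an isomorphism between two such extensions gives an $F$-isomorphism between the corresponding open sets. It respects the six boundary valuations, and therefore extends to the surfaces.
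\end{proof}

We now choose $j$. A del Pezzo surface has finitely many contractions, so the fibres of the moduli map $R^\circ\to(M_\delta)_F$ have dimension at most
\[
\dim\Aut(\overline S)=\max(0,2d-10)<2e=\dim R.
\]
This map is therefore not constant. Take an affine open subset of $M_\delta$ which contains the image of the generic point of $R^\circ$. One of its coordinate functions $j\in\CC(M_\delta)$ gives a rational function on $R$ which is not in $F$. Compose it with a dominant map $\mathbb A^s_F\dashrightarrow R$ and restrict to a general line. We obtain a rational map $u\mapsto P(u)$ from $\mathbb A^1_F$ to $R^\circ$ and a function $J\in F(u)\setminus F$ such that
\begin{equation}\label{eq:J}
j(Y_{P(f)})=J(f)\qquad\text{for all but finitely many }f\in F.
\end{equation}

\subsection{Choice of the parameters}\label{sec:generic}

\begin{prop}\label{prop:generic}
Let $J\in F(u)\setminus F$ and $N\ge0$. There is a family $(f_i)_{i\in I}$ in $F$, with $|I|=|\CC|$, such that the functions $j_i=J(f_i)$ satisfy the following.
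\begin{enumerate}
\item $\cx(j_i)>N$ for all $i$.
\item If $\gamma\in\Bir(B)$ and $j_i\circ\gamma=j_{i'}$, then $i=i'$ and $\gamma=\mathrm{id}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $b=\dim B$. Choose a very ample divisor $A$ on $B$ such that $K_B+A$ is nef and
\[
J=\frac{p_0+p_1u+\dots+p_ru^r}{q_0+q_1u+\dots+q_ru^r},\qquad p_\nu,q_\nu\in H^0(B,A).
\]
For general $x\in B$, the specialization $J_x\in\CC(u)$ is not constant. Let $k\subset\CC$ be a countable algebraically closed field over which all these data are defined.

\smallskip
\emph{Step 1: degrees on curves.} Let $m\ge3$ and $f=s/s'$, with $s,s'\in H^0(B,mA)$ general. We claim that
\begin{equation}\label{eq:height}
(m-2)\,A\cdot C-2g(C)\ \le\ \deg(J(f)|_C)\ \le\ (rm+1)\,A\cdot C
\end{equation}
for every curve $C$ not contained in a certain countable union of proper closed subsets. The upper bound holds because $J(f)$ is a ratio of sections of $(rm+1)A$.

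For the lower bound, recall that on a smooth projective variety, every curve $C$ through a very general point satisfies $K\cdot C\le2g(C)-2$. Indeed, $C$ is a general member of a covering family, and one applies the ramification formula to a generically finite subfamily. The graph of $f$ is a smooth divisor in $B\times\PP^1$, with canonical class $K_B+mA-\mathcal O_{\PP^1}(1)$. Applying the inequality on this graph gives
\[
\deg(f|_C)\ge(m-1)A\cdot C-2g(C)+2.
\]
On the other hand, $f$ is a root of $\sum(p_\nu-J(f)q_\nu)u^\nu$. On the normalization $\widetilde C$ of $C$, this polynomial is non-zero. After clearing denominators, its coefficients are sections of a line bundle of degree $A\cdot C+\deg(J(f)|_C)$. It defines a divisor in $\widetilde C\times\PP^1$ which contains the graph of $f|_C$. Intersecting with $\widetilde C\times\{\mathrm{pt}\}$, we find
\[
\deg(f|_C)\le A\cdot C+\deg(J(f)|_C).
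\]
This proves \eqref{eq:height}. In particular, $\cx(J(f))\ge m-2$.

\smallskip
\emph{Step 2: a bound for $\gamma$.} Let $f,f'$ be as in Step 1, for the same $m$, and suppose that $J(f)\circ\gamma=J(f')$. Let $C$ be a very general intersection of $b-1$ members of $|A|$, and let $g_0$ be its genus. Apply the lower bound in \eqref{eq:height} to $f$ and $\gamma(C)$, and the upper bound to $f'$ and $C$. This gives
\[
A\cdot\gamma(C)\le\frac{2g_0+(rm+1)A^b}{m-2}\le2g_0+(3r+1)A^b.
\]
So the degree of the linear system defining $\gamma$ is bounded independently of $m$. The pull-backs under $\gamma$ of the affine coordinates of $B$ thus have divisors of zeros and poles of bounded degree. These divisors are parametrized by a $k$-scheme of finite type, and they determine the functions up to scalars. Hence there is an integer $D$, \emph{independent of $m$}, such that $\gamma$ is defined over an algebraically closed field $k'\subset\CC$ of transcendence degree at most $D$ over $k$.

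\smallskip
\emph{Step 3: conclusion.} Fix $m\ge\max(N+3,2D+2)$. Choose continuum many pairs $s_i,s_i'\in H^0(B,mA)$ such that all their coordinates, in a basis defined over $k$, are algebraically independent over $k$. Put $f_i=s_i/s'_i$. Step 1 gives (1).

Suppose that $j_i\circ\gamma=j_{i'}$, with $i\ne i'$ or $\gamma\neq\mathrm{id}$, and take $k'$ as in Step 2. As $B(k')$ is Zariski dense in $B$, we can choose general points $x_0,\dots,x_D\in B(k')$. Consider the $2D+2$ complex numbers
\[
\alpha_\nu=f_i(\gamma(x_\nu)),\qquad\beta_\nu=f_{i'}(x_\nu).
\]
They satisfy $J_{\gamma(x_\nu)}(\alpha_\nu)=J_{x_\nu}(\beta_\nu)$, where both rational functions are non-constant and defined over $k'$. So these numbers have transcendence degree at most $D+1$ over $k'$.

Now let $q$ be the number of distinct coordinates of $s_i,s'_i,s_{i'},s'_{i'}$. The field $\Omega$ which they generate over $k'$ has transcendence degree at least $q-D$. The system $|mA|$ separates any $2D+2$ points. If $i=i'$, the points $x_\nu,\gamma(x_\nu)$ are all distinct, since $\gamma\neq\mathrm{id}$. In either case, after a $k'$-linear change of coordinates, the numerators and denominators of the $\alpha_\nu,\beta_\nu$ are $4D+4$ of the $q$ coordinates. Replacing each numerator by the ratio, we see that the $\alpha_\nu,\beta_\nu$ belong to a system of $q$ generators of $\Omega/k'$. So they have transcendence degree at least $(2D+2)-D=D+2$, a contradiction.
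\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Suppose that (1) fails. By \cite{Isk}, every birational self-map of $S$ is a composition of isomorphisms and Sarkisov links, and a link from $S$ starts by blowing up a point in general position. So $\Bir(S)=\Aut(S)$. By Remark~\ref{rem:points} we have $d\le6$, so this group is finite or virtually abelian. Thus (2) and (3) fail. Since (4) implies both (2) and (3), it remains to prove that (1) implies (4).

Choose $\delta$, $j$ and $J$ as in \S\ref{sec:family}, then $N$ as in Proposition~\ref{prop:bounded}, and then $(f_i)_{i\in I}$ as in Proposition~\ref{prop:generic}. After discarding finitely many indices, the surfaces $Y_i=Y_{P(f_i)}$ are walls, by Lemma~\ref{lem:family} and \eqref{eq:J}. Let $\cW$ be the union of their $G$-orbits, and consider the tree of Proposition~\ref{prop:tree}. By Lemma~\ref{lem:vertex}, all the edges $Y_i$ have the common end $v=v(S)$. Its stabilizer $G_v$ contains $\Aut(S)$.

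Suppose that $g\in G$ sends $Y_i$ to $Y_{i'}$. Then $g$ preserves $F$. As $j$ is defined over $\CC$, it sends $j(Y_i)$ to $j(Y_{i'})$. By Proposition~\ref{prop:generic}(2), we have $i=i'$ and $g$ acts trivially on $F$. So the $Y_i$ represent the orbits of edges without repetition, and the stabilizer of $Y_i$ is $\Aut_F(Y_i)$.

Assume that $\delta\neq3$. This stabilizer is generated by an involution $\varphi_i\in\Bir(X/B)$, which exchanges the two ends of $Y_i$. Subdivide each edge at its midpoint. The new edges have trivial stabilizers, and the half-edges joining $v$ to the midpoints of the $Y_i$ form a fundamental domain. By \cite[I.4.4]{Ser},
\[
G=G_v\ast\Big(\bigast_{i\in I}\langle\varphi_i\rangle\Big).
\]

Assume that $\delta=3$. Then the edges have trivial stabilizers. The second end of $Y_i$ is $v_i=v(S'_i)$, where $Y_i\to S'_i$ is the second contraction. Fix an index $0\in I$. By Lemma~\ref{lem:family}(3), there are $\varphi_i\in\Aut(L/F)=\Bir(X/B)$ which send $S'_0$ to $S'_i$, with $\varphi_0=\mathrm{id}$. Thus $\varphi_iv_0=v_i$. We apply the structure theorem \cite[I.5.4]{Ser}. If $v_0\notin Gv$, the quotient graph has two vertices, and
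\[
G=G_v\ast G_{v_0}\ast\Big(\bigast_{i\neq0}\langle\varphi_i\rangle\Big),
\]
where these $\varphi_i$ have infinite order. If $v_0=\psi v$ with $\psi\in G$, the quotient graph has one vertex, and $G$ is the free product of $G_v$ and the free group on the elements $\varphi_i\psi$, $i\in I$. Another basis of this free group consists of $\psi$ and the $\varphi_i$ with $i\neq0$. In both cases (4) holds, with index set $I\setminus\{0\}$.

Finally, let $B$ be a curve. Then $S(F)$ is Zariski dense in $S$ \cite[IV.6.8 and IV.6.10]{Kol96}. So (1) holds exactly when $d\ge2$. In that case $e_0=1$ and $\delta=1$, so the $\varphi_i$ are Bertini involutions.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:kernel} and~\ref{thm:simple}}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
In a free product, the centralizer of a non-trivial element is either cyclic or contained in a conjugate of a factor. Hence every element of $G$ with uncountable centralizer is conjugate into $G_0$, and so lies in the kernel. This applies to the elements of a connected algebraic group of positive dimension, since their centralizers have positive dimension.

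Let $X\dashrightarrow Z$ be a fibration in rational curves. The group $\Gamma=\Bir(X/Z)$ is the automorphism group of a conic, so it equals $Q^*/\CC(Z)^*$ for a quaternion algebra $Q$, possibly split. Each element of $Q$ lies in a commutative subalgebra of dimension $2$. So each element of $\Gamma$ has uncountable centralizer, and fixes a vertex of the Bass--Serre tree of the free product. Edge stabilizers are trivial, so a non-trivial element fixes only one vertex, and the product of two such elements with different fixed vertices would be hyperbolic. Therefore $\Gamma$ fixes a unique vertex, whose stabilizer is conjugate to $G_0$. A transformation which permutes the fibres normalizes $\Gamma$, so it fixes this vertex as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We may assume that $X$ is smooth and projective. Suppose first that $X$ is ruled, that is, birational to $\PP^1\times Z$. If $Z$ is a point, then $\Bir(X)=\PGL_2(\CC)$ is simple. If $Z$ is a rational curve, then $\Bir(X)$ is not simple by \cite{CL}. If $Z$ is an irrational curve, then $\PSL_2(\CC(Z))$ is a proper normal subgroup. If $\dim Z\ge2$, then $\Bir(X)$ surjects onto an infinite direct sum of copies of $\ZZ/2$ by \cite[Theorem B]{BLZ}.

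Suppose now that $X$ is not ruled. Let $k_0\subset\CC$ be a countable algebraically closed field of definition of $X$. The group $\Bir(X_{k_0})$ is countable, so some $g_0\in\Bir(X)$ is not defined over $k_0$. The smallest field of definition of its graph over $k_0$ contains an element $t\notin k_0$. Complete $t$ to a transcendence basis $\{t\}\sqcup\Sigma$ of $\CC/k_0$, and let $k$ be the algebraic closure of $k_0(\Sigma)$ in $\CC$. Then $\CC$ is an algebraic closure of $k(t)$, and $g_0\notin\Bir(X_k)$. Moreover, $k$ is isomorphic to $\CC$ over $k_0$. So $\Bir(X_k)$ is a proper subgroup of $\Bir(X)$ which is isomorphic to $\Bir(X)$. We construct a retraction onto it.

Extend the $t$-adic valuation of $k(t)$ to $\CC$. Each $g\in\Bir(X)$ is defined over a finite extension $k(C)$ of $k(t)$, where $C$ is a smooth projective curve over $k$. The valuation determines a point $c\in C(k)$. View $g$ as a birational transformation of $X_k\times C$ over $C$. By Abhyankar's lemma \cite[VI.1.2]{Kol96}, a divisor contracted by a birational map between smooth projective varieties is ruled. Since $X_k$ is not ruled, $g$ maps $X_k\times\{c\}$ birationally onto itself. Let $\mathrm{sp}(g)\in\Bir(X_k)$ be this restriction.

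It does not change when $k(C)$ is enlarged, and it is compatible with composition. We obtain a homomorphism
\[
\mathrm{sp}\colon\Bir(X)\to\Bir(X_k),
\]
which is the identity on $\Bir(X_k)$. Its image is non-trivial, and its kernel contains $g_0\,\mathrm{sp}(g_0)^{-1}\neq\mathrm{id}$. So $\Bir(X)$ is not simple.
\end{proof}

\end{document}
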